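\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\Sp{{\mathbb S}}
\newcommand\cH{{\mathcal H}}
\newcommand\cS{{\mathcal S}}
\newcommand\cV{{\mathcal V}}
\newcommand\so{{\mathfrak{so}}}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Creation of entropic chaos]
{Instantaneous creation of entropic chaos\\
in Kac's particle system without angular cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the entropy of Kac's $N$-particle system without angular
cutoff is of order $N$ at every positive time, even if the system starts
from a single configuration. Under a moment bound, the entropy per particle
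is at most $\frac2s\log\frac1t+C$ for $t\le1$, where $2s$ is the order of the
angular singularity. The factor $2/s$ is optimal for Maxwellian molecules and
hard potentials. For these cross sections, weak chaos implies entropic chaos
at all positive times, so that Boltzmann's entropy is derived with no
assumption on the initial entropy. The proof rests on a hypoelliptic
logarithmic Sobolev inequality whose constants do not depend on $N$.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

We study the particle system introduced by Kac \cite{Kac} in order to derive
the spatially homogeneous Boltzmann equation
\begin{equation}\label{bol}
\partial_tf(v)=\int_{\RR^3}\int_{\Sp^2}B(v-v_*,\sigma)
\{f(v')f(v_*')-f(v)f(v_*)\}\,d\sigma dv_*,
\end{equation}
where
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad
v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
For $N\ge3$, it is a Markov process on the sphere
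\[
\cS_N=\Big\{V=(v_1,\dots,v_N)\in\RR^{3N}\,;\ \sum_iv_i=0,\
\sum_i|v_i|^2=3N\Big\},
\]
reversible with respect to the uniform probability measure $\mu_N$. Its law
$F_t$ solves the master equation
\begin{equation}\label{master}
\frac d{dt}\int\varphi\,dF_t=\int L\varphi\,dF_t,\quad
L\varphi(V)=\frac1N\sum_{i<j}\int_{\Sp^2}B(v_i-v_j,\sigma)
\{\varphi(V'_{ij})-\varphi(V)\}\,d\sigma,
\end{equation}
for $\varphi\in C^2$. Here $V_{ij}'$ is obtained from $V$ by a collision of
$v_i$ and $v_j$, and the integration in the azimuth of $\sigma$ is performed
first. The initial law $F_0$ can be any probability measure on $\cS_N$.

The cross section has the form $B(z,\sigma)=\Phi(|z|)b(\cos\theta)$, where
$\theta$ is the angle between $z$ and $\sigma$. We assume that $b$ vanishes
for $\theta>\pi/2$, is continuous and positive for $0<\theta\le\pi/2$, and
satisfies
\begin{equation}\label{ang}
\lim_{\theta\to0}\theta^{2+2s}b(\cos\theta)\in(0,\infty)
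\quad\mbox{for some }0<s<1 .
\end{equation}
The kinetic factor is
\begin{equation}\label{kin}
\Phi(r)=r^\gamma\ \mbox{ if }0\le\gamma\le1,\qquad
\Phi(r)=\max\{r,\varepsilon\}^\gamma\ \mbox{ if }-3<\gamma<0 .
\end{equation}
The cases $\gamma>0$, $\gamma=0$ and $\gamma<0$ are called hard potentials,
Maxwellian molecules and soft potentials, and inverse power laws correspond
to $\gamma=1-4s$. The parameter $\varepsilon\in(0,1]$ serves to define the
process from every configuration, see Proposition \ref{process}. It may depend
on $N$ in any way, since our estimates are independent of it.

Let us introduce some notation. For a probability measure $F$ on $\cS_N$, put
\[
\cH(F)=\int F\log F\,d\mu_N,\qquad m_p(F)=\frac1N\sum_i\int|v_i|^p\,dF .
\]
We identify $F$ with its density, and $\cH(F)=\infty$ if there is none. The
marginal of $F$ on the first $k$ velocities is $F^{(k)}$, and
$\pi_V=N^{-1}\sum_i\delta_{v_i}$ is the empirical measure. For a probability
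measure $\lambda$ on $\RR^d$, let $H(\lambda)$ be its entropy relative to the
standard Gaussian measure. We put $H_\delta(\lambda)=H(P_\delta\lambda)$,
where $P_\delta\lambda$ is the law of
$e^{-\delta}X+(1-e^{-2\delta})^{1/2}Z$, with $X$ of law $\lambda$ and $Z$ an
independent standard Gaussian vector. Recall that
$H_\delta(\lambda)\uparrow H(\lambda)$ as $\delta\downarrow0$. The following
notions come from \cite{Kac} and \cite{CCLLV}.

\begin{defi}
A sequence of permutation symmetric probability measures $F^N$ on $\cS_N$ is
$f$-chaotic if $(F^N)^{(k)}\to f^{\otimes k}$ weakly for every $k$. It is
entropically $f$-chaotic if, in addition, $\cH(F^N)/N\to H(f)<\infty$.
\end{defi}

Chaos is equivalent to the convergence in probability of $\pi_V$ to $f$, see
\cite{Szn}. Entropic chaos is strictly stronger, cf.\ \cite{Ein}, and it is
the property which turns the decay of $\cH$ into Boltzmann's $H$-theorem.
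Mischler and Mouhot \cite{MM} proved that it is propagated for hard spheres
and Maxwellian molecules. Rates were obtained in \cite{HM,Car} from bounds on
the Fisher information. Such bounds have recently given propagation of chaos
for soft potentials \cite{FM,Liu} and for the Landau equation \cite{FW}, also
in the entropic sense in \cite{FW,Liu}. All these results on the entropy
start from laws which are already entropically chaotic. Weak chaos, on the
other hand, is known to propagate from deterministic configurations
\cite{CF,Hey}. Its generation at large times was studied in \cite{LV} by means
of cumulants.

For the limit equation \eqref{bol}, the singularity \eqref{ang} makes an
assumption on the initial entropy unnecessary. Solutions whose initial datum
is not a Dirac mass become smooth at once for Maxwellian molecules \cite{MY},
and results for other potentials are given in \cite{Fou,MWY}. As far as we
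know, it has remained open whether the particle system has this property
uniformly in $N$. The coercivity estimates for \eqref{bol}, which go back to
\cite{ADVW}, use the product structure $f(v)f(v_*)$. This structure is absent
from $F_t$, and the entropy $\cH(F_t)$ is not controlled by marginals of fixed
order. Our purpose is to answer this question. Note that the answer is
negative under angular cutoff, since an atom of $F_0$ then persists and
$\cH(F_t)=\infty$ for all $t$.

The main results are the following two theorems.

\begin{theo}\label{thm1}
Assume \eqref{ang} and \eqref{kin}, and let $p>2$, $m>0$. There is a constant
$C$, depending only on $b,\gamma,p,m$, such that for every $N\ge3$ and every
probability measure $F_0$ on $\cS_N$ with $m_p(F_0)\le m$,
\begin{equation}\label{main}
\frac1N\cH(F_t)\le\frac2s\log^+\frac1t+C\qquad\mbox{for all }t>0 .
\end{equation}
If $\gamma\ge0$, the factor $2/s$ cannot be replaced by a smaller one.
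If $\gamma>0$, then $\cH(F_t)/N\le C_0(1+\log^+(1/t))$ for every $F_0$, where
$C_0$ depends only on $b$ and $\gamma$.
\end{theo}

\begin{theo}\label{thm2}
Assume \eqref{ang} and \eqref{kin}. Let $F_0^N$ be symmetric probability
measures on $\cS_N$. If $\gamma\le0$, assume that $\sup_Nm_p(F_0^N)<\infty$
for some $p>2$.

\noindent{\rm(1)} There exist $a,c>0$ such that, for any $0<t_0<T$ and some
$C$ independent of $N$,
\[
\Big|\frac1N\cH(F^N_t)-\int H_{N^{-a}}(\pi_V)\,dF_t^N(V)\Big|\le CN^{-c}
\]
for all $t\in[t_0,T]$ outside a set of Lebesgue measure at most $CN^{-c}$.

\noindent{\rm(2)} Suppose that $F_t^N$ is $f_t$-chaotic for each $t>0$. Then
$F_t^N$ is entropically $f_t$-chaotic, and
$(F_t^N)^{(k)}\to f_t^{\otimes k}$ in total variation for all $k$. This holds
for every $t>0$ if $\gamma\ge0$, and for almost every $t>0$ if $\gamma<0$.
\end{theo}

Part (1) involves no assumption of chaos. It says that the Gibbs entropy per
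particle agrees with the mean Boltzmann entropy of the slightly smoothed
empirical measure. To apply part (2), take configurations $V^N$ with
$\pi_{V^N}\to f_0$ and assign the labels at random, so that
$\cH(F_0^N)=\infty$. When $s<1/2$, weak chaos at positive times is proved in
\cite{CF} for $\gamma=0$, given a bounded moment of order greater than four.
It is proved in \cite{Hey} for $0<\gamma\le1$, given a bounded moment of
sufficiently high order and a convexity condition on the angular factor. In
these cases we conclude that $\cH(F_t^N)/N\to H(f_t)$ for every $t>0$, where
$f_t$ is the solution of \eqref{bol} starting from the measure $f_0$.

Both theorems follow from an inequality for the dissipation
\[
D(F)=\frac1{2N}\sum_{i<j}\int_{\cS_N}\int_{\Sp^2}B(v_i-v_j,\sigma)
\Big(\sqrt{F(V'_{ij})}-\sqrt{F(V)}\Big)^2d\sigma d\mu_N .
\]

\begin{lemm}\label{key}
Let $p>2$ and $\kappa=\frac{p-2}{16(p-1)}$. There is a constant $C$,
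depending only on $b$ and $p$, with the following property. If $N\ge3$, $F$ is
a probability density on $\cS_N$, and
$\Lambda=m_p(F)^{1/\kappa}(1+D(F)/N)$, then
\begin{align}
\frac1N\cH(F)&\le\frac2s\log\Lambda+C,\label{key1}\\
\frac1N\big|\cH(F)-H_\delta(F)\big|&\le
C(\delta^{s/2}\Lambda)^\kappa+C(N\delta)^{-1/2},\qquad0<\delta\le1.\label{key2}
\end{align}
In $H_\delta(F)$, we regard $F$ as a measure on $\RR^{3N}$.
\end{lemm}

We now deduce the theorems from Lemma \ref{key} and the auxiliary propositions
of the Appendix. We write $A\lesssim A'$ if $A\le CA'$ with $C$ independent of
$N$ and $\varepsilon$.

\begin{proof}[Proof of Theorem \ref{thm1}]
The map $F_0\mapsto F_t$ is weakly continuous by Proposition \ref{process}.
Moreover, $m_p$ is weakly continuous and $\cH$ is weakly lower semicontinuous.
Hence we may assume $\cH(F_0)<\infty$. Put $h(t)=\cH(F_t)/N$. By
\eqref{H-thm}, $h$ is non-increasing, and $g(t)=h(t)-4t$ satisfies
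$g'\le-4(1+D(F_t)/N)$ almost everywhere.

Let $t\le1$, and suppose that $m_p(F_r)\le\bar m$ for $r\in[t/2,t]$. On this
interval, \eqref{key1} gives
$e^{sg(r)/2}\lesssim\bar m^{1/\kappa}(1+D(F_r)/N)$. The increasing function
$e^{-sg/2}$ therefore satisfies $(e^{-sg/2})'\gtrsim\bar m^{-1/\kappa}$ almost
everywhere. Integrating over $[t/2,t]$, we get
\begin{equation}\label{h-bound}
h(t)\le\frac2s\log\frac1t+\frac2{s\kappa}\log\bar m+C .
\end{equation}
If $\gamma\ge0$, the upper bounds of the theorem follow from \eqref{h-bound},
Proposition \ref{moments}(1) and the monotonicity of $h$.

If $\gamma<0$, we may assume $p\le3$. Fix $T\ge1$ and let
$\bar m=\sup_{t\le T}m_p(F_t)$, which is finite because $\cS_N$ is compact. By
\eqref{H-thm} and the Cauchy--Schwarz inequality,
\[
\int_t^{2t}(D(F_r)/N)^{1/2}dr\le(t\,h(t))^{1/2}.
\]
We sum over $t=2^{-k}T$, $k\ge1$, and use \eqref{h-bound}. Then Proposition
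\ref{moments}(2) and Gronwall's lemma yield
$\bar m\le C_T\{m+(1+\log\bar m)^{1/2}\}$. Thus $\bar m$ is bounded
independently of $N$ and $\varepsilon$, and \eqref{main} follows.

The optimality of $2/s$ follows from Proposition \ref{sharp}, on letting
$N\to\infty$ and then $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $p=4$ if $\gamma>0$, and put $h_N(t)=\cH(F_t^N)/N$. The preceding proof
and \eqref{H-thm} show that, for $0<t_0<T$,
\begin{equation}\label{unif}
\sup_{t_0\le t\le T}\big\{m_p(F_t^N)+h_N(t)\big\}
+\frac1N\int_{t_0}^TD(F_t^N)\,dt\le C_{t_0,T}.
\end{equation}
Let $a$ be as in Proposition \ref{coarse}, and let $\delta=N^{-a}$. We have
$D(F_t^N)/N\le\delta^{-s/4}$ outside a set of measure $O(\delta^{s/4})$.
Hence \eqref{key2} and \eqref{emp} give part (1) with $c=a\kappa s/4$.

We turn to part (2). Entropy relative to a product measure is superadditive,
so Proposition \ref{marginal} gives
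\begin{equation}\label{super}
\Big\lfloor\frac{N-2}k\Big\rfloor H\big((F_t^N)^{(k)}\big)
\le Nh_N(t)+C\log N .
\end{equation}
Taking $k=1$ and using lower semicontinuity, we find
$H(f_t)\le\liminf_N h_N(t)$. In particular, $H(f_t)$ is locally bounded on
$(0,\infty)$.

For the opposite inequality, note that chaos and the moment bound imply
$\int W_2(\pi_V,f_r)\,dF_r^N\to0$ for $r>0$, where $W_2$ is the quadratic
Wasserstein distance. For fixed $\delta$, Proposition \ref{coarse} then shows
that $H_\delta(F_r^N)/N\to H_\delta(f_r)\le H(f_r)$, and that this sequence is
uniformly bounded. This also shows that $r\mapsto H(f_r)$ is measurable.
If $0<\eta\le\min\{1,t/2\}$, the monotonicity of $h_N$, \eqref{key2},
\eqref{unif} and Jensen's inequality give
\[
h_N(t)\le\frac1\eta\int_{t-\eta}^t\frac{H_\delta(F_r^N)}N\,dr
+C_t\Big(\frac{\delta^{s/2}}\eta\Big)^\kappa+C(N\delta)^{-1/2}.
\]
Letting $N\to\infty$ and then $\delta\to0$, we obtain
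\begin{equation}\label{limsup}
\limsup_{N\to\infty}h_N(t)\le\frac1\eta\int_{t-\eta}^tH(f_r)\,dr .
\end{equation}
Consequently $h_N(t)\to H(f_t)$ at every Lebesgue point of $r\mapsto H(f_r)$.
At such a point, put $\lambda_N=(F_t^N)^{(k)}$ and $\lambda=f_t^{\otimes k}$.
By \eqref{super}, $\limsup H(\lambda_N)\le H(\lambda)$. Pinsker's inequality
and lower semicontinuity now give
\[
\frac14\|\lambda_N-\lambda\|_{L^1}^2\le
H(\lambda_N)+H(\lambda)-2H\Big(\frac{\lambda_N+\lambda}2\Big)\longrightarrow0 .
\]

To finish, we show that $H(f_t)$ is continuous on $(0,\infty)$ when
$\gamma\ge0$. For $\varphi\in C_b^2(\RR^3)$, the function
$\int B\{\varphi(v')-\varphi(v)\}d\sigma$ is continuous and
$O(1+|v-v_*|^{2+\gamma})$. By Proposition \ref{moments}(1), we can pass to the
limit in \eqref{master} with the test function $\varphi(v_1)$. Thus $f_t$ is a
weakly continuous weak solution of \eqref{bol} on $(0,\infty)$, with mean $0$
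and energy $3$. It is enough to prove that $f_t$ is locally bounded in
$H^1(\RR^3)$. Indeed, it is then continuous in $L^1\cap L^2$, which together
with the energy bound gives the continuity of the entropy.

Let $\gamma>0$, and let $t_1$ be a Lebesgue point. For $t\ge t_1$, we have
$H(f_t)\le\lim h_N(t_1)=H(f_{t_1})$, and all moments of $f_t$ are bounded. The
main theorem of \cite{AMUXY} states, for $\gamma>\max\{-2s,-1\}$, that a weak
solution which conserves mass, momentum and energy, whose entropy stays below
its finite initial value, and whose moments are all bounded, is locally
bounded in the Schwartz space after the initial time. Since $t_1$ can be
arbitrarily small, this case is settled.

Let $\gamma=0$. Solutions of finite energy are unique \cite{TV}, and by
Theorem 1.3 of \cite{MY} they belong to $H^\infty(\RR^3)$ at positive times
unless the initial datum is a Dirac mass. Hence $f_t\in H^1$ for each $t>0$.
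The Fourier transform $\psi$ of $f_t$ satisfies Bobylev's equation
$\partial_t\psi=\int b\,\{\psi(\xi^+)\psi(\xi^-)-\psi(\xi)\}d\sigma$, where
$\xi^\pm=(\xi\pm|\xi|\sigma)/2$. Since $|\psi|\le1$, we have
\[
2\,\mathrm{Re}\big\{(\psi(\xi^+)\psi(\xi^-)-\psi(\xi))\overline{\psi(\xi)}\big\}
\le|\psi(\xi^+)|^2-|\psi(\xi)|^2 .
\]
As $|\xi^+|=|\xi|\cos(\theta/2)$, the change of variable $\xi\to\xi^+$ gives
\[
\frac d{dt}\int_{|\xi|\le R}|\xi|^2|\psi|^2d\xi\le
\int_{\Sp^2}b\,\Big(\cos^{-5}\frac\theta2-1\Big)d\sigma
\int_{|\xi|\le R}|\xi|^2|\psi|^2d\xi .
\]
The angular integral is finite and $R$ is arbitrary, so $\|f_t\|_{H^1}$ is
locally bounded.
\end{proof}

Section \ref{s2} is devoted to the proof of Lemma \ref{key}. In the Appendix,
we construct the process, estimate its moments, compare the various
entropies, and give the example which shows that \eqref{main} is sharp.

\section{Degenerate coercivity estimate for $N$ particles}\label{s2}

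A grazing collision moves two velocities orthogonally to their difference. If
all velocities lie on a straight line, collisions produce no motion along
that line at first order. For \eqref{bol}, Morimoto and Yang \cite{MY} overcame
this degeneracy by using the fact that the solution leaves the line
immediately. Here the missing direction is recovered from commutators of
collisions among three particles, in the manner of H\"ormander \cite{Hor}.
Pairs give regularity of order $s$ in two directions per particle, and
triples give regularity of order $s/2$ in all three. We add up these local
estimates by writing the entropy as an integral of the Fisher information
along a heat flow which commutes with rotations, a device used for Kac's model
by Villani \cite{Vil}.

In this section, constants depend only on $b$ and $p$. We may assume that $F$
is bounded. Indeed, $D(\min\{F,k\})\le D(F)$, and after normalization
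$\cH$, $m_p$ and $H_\delta$ converge as $k\to\infty$, the last one by
\eqref{lip}.

Let $\cV=\{x\in\RR^{3N};\ \sum x_i=0\}$, of dimension $n=3N-3\ge6$, and let
$\nu$ be the standard Gaussian measure on $\cV$. We extend $F$ to $\cV$ as a
homogeneous function of degree zero. Then $\cH(F)=\int F\log F\,d\nu$. Under
both $\nu$ and $F\nu$, the variable $|x|^2$ has the law $\chi^2_n$ and is
independent of $x/|x|$. We shall use
\begin{equation}\label{chi}
\int|x|^4d\nu=n(n+2),\qquad\int|x|^{-4}d\nu=\frac1{(n-2)(n-4)} .
\end{equation}

For a set $J$ of two or three indices, let
$\cV_J=\{x\in\cV;\ x_i=0\mbox{ for }i\notin J\}$. Let $\Pi_J$ be the orthogonal
projection on $\cV_J$, and put $\rho_J(x)=|\Pi_Jx|$. Thus
\[
\rho_J(x)^2=\frac1{|J|}\sum_{\{i,j\}\subset J}|x_i-x_j|^2 .
\]
The elements of $\so(\cV_J)$, that is, the antisymmetric maps of $\cV_J$, are
extended by zero to $\cV$. With $w(r)=\min\{r,r^{-3}\}$, define
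\[
d_{\{i,j\}}=\int_\cV\int_{\Sp^2}w(\rho_{\{i,j\}})\,b\,
\Big(\sqrt{F(x'_{ij})}-\sqrt{F(x)}\Big)^2d\sigma d\nu,\qquad
d_J=\sum_{\{i,j\}\subset J}d_{\{i,j\}} .
\]
We have $w\le\Phi$ and $w(Rr)\le\max\{R,R^{-3}\}w(r)$. Integrating first in
$|x|$ and using \eqref{chi}, we see that the averages over $J$ satisfy
\begin{equation}\label{av-d}
\Av_{|J|=k}d_J\lesssim\Delta:=1+D(F)/N,\qquad k=2,3 .
\end{equation}

\subsection{Rotations of two and of three particles}

Put $s_2=s$ and $s_3=s/2$. We claim that, for $|J|=k$,
$\Omega\in\so(\cV_J)$ with $\|\Omega\|\le1$, and $0<h\le1$,
\begin{equation}\label{rot}
\int w(\rho_J)\,\big|\sqrt F\circ e^{h\Omega}-\sqrt F\big|^2d\nu
\lesssim h^{2s_k}d_J .
\end{equation}
The rotation $e^{h\Omega}$ preserves $\nu$ and $\rho_J$. By the triangle
inequality, it is therefore enough to treat $h\le h_0$, where $h_0$ is a small
absolute constant.

\subsubsection{The case of a pair}
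Let $J=\{i,j\}$. The map $e^{h\Omega}$ fixes $x_i+x_j$, $|x_i-x_j|$ and the
other velocities. It acts on $\omega=(x_i-x_j)/|x_i-x_j|$ by a rotation $R$
with $\|R-I\|\le h$. For a function $u$ on $\Sp^2$, we average the inequality
\[
|u(R\omega)-u(\omega)|^2\le2|u(R\omega)-u(\sigma)|^2+2|u(\sigma)-u(\omega)|^2
\]
over the cap $|\sigma-\omega|\le h$, whose area is $\pi h^2$. On this cap, both
$b(\omega\cdot\sigma)$ and $b(R\omega\cdot\sigma)$ are $\gtrsim h^{-2-2s}$.
Hence
\[
\int_{\Sp^2}|u(R\omega)-u(\omega)|^2d\omega\lesssim
h^{2s}\iint b(\omega\cdot\sigma)|u(\sigma)-u(\omega)|^2d\sigma d\omega .
\]
Under $\nu$, the direction $\omega$ is uniform and independent of the
variables which are fixed. This proves \eqref{rot} for $k=2$.

\subsubsection{The case of a triple}
Let $J=\{1,2,3\}$, and identify $\cV_J$ with $\RR^2\otimes\RR^3$. Then
$\cV_{\{1,3\}}=e\otimes\RR^3$ and $\cV_{\{2,3\}}=e'\otimes\RR^3$, where $e,e'$
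are unit vectors with $e\cdot e'=1/2$. If $Q,Q'$ are the projections on $e,e'$,
the Lie algebras of these two pairs are $Q\otimes\so(3)$ and
$Q'\otimes\so(3)$. Writing $\{A,A'\}=AA'+A'A$, we have
\[
2[Q\otimes A,Q'\otimes A']=\{Q,Q'\}\otimes[A,A']+[Q,Q']\otimes\{A,A'\}.
\]
By exchanging $A$ and $A'$, we see that each term on the right is a
combination of such brackets. The matrices $[A,A']$ span $\so(3)$. If $A,A'$
are the vector products with $y,y'$, then
$\{A,A'\}=S-(\operatorname{tr}S)I$ with $S=y\otimes y'+y'\otimes y$, so these
matrices span the space $\Sym(3)$ of symmetric matrices. Moreover, $Q$, $Q'$
and $\{Q,Q'\}$ span $\Sym(2)$, and $[Q,Q']$ spans $\so(2)$. Since
\[
\so(\cV_J)=\big(\Sym(2)\otimes\so(3)\big)\oplus\big(\so(2)\otimes\Sym(3)\big)
\]
has dimension $15$, we conclude the following. If $(M_i)$ and $(M'_j)$ are
bases of the two pair algebras, consisting of elements of norm one, then
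$M_i$, $M'_j$ and $[M_i,M'_j]$ form a basis of $\so(\cV_J)$.

For $u\ge0$, put
\[
C_{ij}(u)=e^{\sqrt uM_i}e^{\sqrt uM_j'}e^{-\sqrt uM_i}e^{-\sqrt uM'_j},
\qquad C_{ij}(-u)=C_{ij}(u)^{-1}.
\]
This is a $C^1$ curve with $C_{ij}'(0)=[M_i,M_j']$. We apply the inverse
function theorem at the origin of $\RR^{15}$ to the product
$\prod e^{u_iM_i}\prod e^{u_j'M_j'}\prod C_{ij}(u_{ij})$. For $h\le h_0$, it
gives $e^{h\Omega}=R_{42}\cdots R_1$, where each $R_l$ is of the form
$e^{uM_i}$ or $e^{uM_j'}$ with $|u|\lesssim\sqrt h$. This construction does not
involve $N$.

Let $U_3$ be the set where $|x_1-x_3|$ and $|x_2-x_3|$ are both at least
$\rho_J/2$. If $x\in U_3$ and $h_0$ is small, these two distances lie between
$\rho_J/4$ and $\sqrt2\rho_J$ at all the points $R_{l-1}\cdots R_1x$. At these
points, $w(\rho_J)$ is thus comparable with $w(\rho_{\{1,3\}})$ and
$w(\rho_{\{2,3\}})$. Telescoping, and using the invariance of $\nu$ and the
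case of a pair, we get
\[
\int_{U_3}w(\rho_J)\big|\sqrt F\circ e^{h\Omega}-\sqrt F\big|^2d\nu
\lesssim h^s\big(d_{\{1,3\}}+d_{\{2,3\}}\big).
\]
Define $U_1,U_2$ in the same way. The longest side of the triangle
$x_1x_2x_3$ has length at least $\rho_J$, and one of its endpoints is at
distance at least $\rho_J/2$ from the third vertex. Hence
$U_1\cup U_2\cup U_3=\cV$, and \eqref{rot} holds for $k=3$.

\subsection{Rotational derivatives along the Ornstein--Uhlenbeck flow}

Let $\tau>0$, $\alpha=e^{-\tau}$ and $\beta=(1-\alpha^2)^{1/2}$. On densities
with respect to $\nu$, the flow acts by
$P_\tau F(x)=\int F(\alpha x+\beta y)\,d\nu(y)$. Take independent vectors $X_0$
and $Z$ in $\cV$ with laws $F\nu$ and $\nu$, and put
\[
X=\alpha X_0+\beta Z,\qquad Y=\beta X_0-\alpha Z,\qquad
q=\nabla\log P_\tau F(X)\in\cV .
\]
The pair $(X,Y)$ has the law $F(\alpha x+\beta y)\,d\nu(x)d\nu(y)$. Both $|X|^2$
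and $|Y|^2$ have the law $\chi_n^2$, because their laws depend only on that of
$|X_0|$. Differentiation of the Gaussian kernel gives
\begin{equation}\label{score}
q=\frac\alpha\beta\,\EE[Y|X]=X-\frac1\beta\,\EE[Z|X].
\end{equation}
Let $I(\tau)=\EE|q|^2$. By de Bruijn's identity and \eqref{score},
\begin{equation}\label{bruijn}
\int P_\delta F\log P_\delta F\,d\nu=\int_\delta^\infty I(\tau)\,d\tau
\quad(\delta\ge0),\qquad I(\tau)\le\frac n{e^{2\tau}-1}.
\end{equation}
By homogeneity,
\[
P_\tau F(Rx)=\int F(\alpha x+\beta y)R^ne^{-(R^2-1)|y|^2/2}\,d\nu(y).
\]
Differentiating at $R=1$, we find $X\cdot q=\EE[\,n-|Y|^2\,|X]$, and therefore
\begin{equation}\label{radial}
\EE(X\cdot q)^2\le2n .
\end{equation}

From now on, $\tau\le1$. Fix $k\in\{2,3\}$, and choose for each $J$ with
$|J|=k$ an element $\Omega=\Omega_J\in\so(\cV_J)$ with $\|\Omega\|\le1$. We shall
prove that
\begin{equation}\label{L2}
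\Av_{|J|=k}\EE(\Omega_JX\cdot q)^2\lesssim
\beta^{-2}(\tau^{s_k}\Lambda)^{2\kappa}.
\end{equation}
Write $\partial_\Omega=\Omega x\cdot\nabla$, and let $\|\cdot\|_1$ be the norm of
$L^1(\nu)$. For bounded $\varphi$, the measure $(P_\tau\varphi)\nu$ has the
Lebesgue density $\int g(x-\alpha y)\varphi(y)\,d\nu(y)$, where $g$ is the
density of $\beta Z$. The vector field $\partial_\Omega$ annihilates the density
of $\nu$. With $x=\alpha y+\beta z$, we compute
\begin{align*}
\partial_\Omega\,g(x-\alpha y)&=-\frac\alpha\beta(z\cdot\Omega y)\,g(x-\alpha y),\\
\partial_\Omega^2\,g(x-\alpha y)&=\Big\{\frac{\alpha^2}{\beta^2}
\big((z\cdot\Omega y)^2-|\Omega y|^2\big)
-\frac\alpha\beta\,\Omega z\cdot\Omega y\Big\}g(x-\alpha y).
\end{align*}
Since $|\Omega y|$ and $|\Omega^2y|$ are at most $\rho_J(y)$, it follows that
\begin{equation}\label{heat}
\|\partial_\Omega P_\tau\varphi\|_1\le\beta^{-1}\|\rho_J\varphi\|_1,\qquad
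\|\partial_\Omega^2P_\tau\varphi\|_1\lesssim\beta^{-2}\|(1+\rho_J^2)\varphi\|_1 .
\end{equation}

For $0<r\le1$, split $F=F_1+F_2$ with $F_1=F\,{\bf1}_{\{r<\rho_J<1/r\}}$. On the
support of $F_2$ we have $\rho_J\le r(1+\rho_J^2)$, so that
\[
\beta\|\partial_\Omega P_\tau F_2\|_1\le r\|(1+\rho_J^2)F\|_1 .
\]
On the support of $F_1$ we have $w(\rho_J)\ge r^3$. Thus \eqref{rot} and the
Cauchy--Schwarz inequality give
$\|F_1\circ e^{h\Omega}-F_1\|_1\lesssim r^{-3/2}h^{s_k}d_J^{1/2}$. The operator
$P_\tau$ is a contraction of $L^1(\nu)$ which commutes with rotations. By
Taylor's formula,
\[
\|\partial_\Omega P_\tau F_1\|_1\le h^{-1}\|F_1\circ e^{h\Omega}-F_1\|_1
+h\|\partial_\Omega^2P_\tau F_1\|_1 .
\]
We choose $h=r\beta$ and use \eqref{heat}. The variable
$\zeta=\beta\,\Omega X\cdot q$ then satisfies
\[
\EE|\zeta|=\beta\|\partial_\Omega P_\tau F\|_1\lesssim
r\,\EE\big(1+\rho_J(X_0)^2\big)+r^{-3}\beta^{s_k}d_J^{1/2},
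\]
where the last term can be omitted if $r=1$. We have
$\Av\EE\rho_J(X_0)^2\lesssim1$ and $\beta^2\le2\tau$. Using \eqref{av-d} and
taking $r=\min\{1,(\tau^{s_k}\Delta)^{1/8}\}$, we obtain
\[
\Av\EE|\zeta|\lesssim(\tau^{s_k}\Delta)^{1/8}.
\]
On the other hand, \eqref{score} and the antisymmetry of $\Omega$ show that
$\zeta=-\alpha\,\EE[Z\cdot\Omega X_0|X]$. Hence
$\Av\EE|\zeta|^p\lesssim\Av\EE\rho_J(X_0)^p\lesssim m_p(F)$. By H\"older's
inequality,
\[
\Av\EE\zeta^2\le\big(\Av\EE|\zeta|\big)^{\frac{p-2}{p-1}}
\big(\Av\EE|\zeta|^p\big)^{\frac1{p-1}}
\lesssim(\tau^{s_k}\Delta)^{2\kappa}\,m_p(F)^{\frac1{p-1}} .
\]
Since $m_p(F)\ge1$, this proves \eqref{L2}.

\subsection{Summation over the particles}

For $x,y\in\cV$, put
\[
\Theta_2(x,y)=\sum_{i,j}|x_i\times y_j|^2,\qquad\Theta_3(x,y)=|x|^2|y|^2,
\]
and
\[
K_J(x,y)=|\Pi_Jx|^2|\Pi_Jy|^2-(\Pi_Jx\cdot\Pi_Jy)^2 .
\]
We claim that
\begin{equation}\label{algebra}
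\Theta_k(x,y)\lesssim N^2\Av_{|J|=k}K_J(x,y)+(x\cdot y)^2,\qquad k=2,3 .
\end{equation}

For $k=2$, we have $4K_{\{i,j\}}=|(x_i-x_j)\times(y_i-y_j)|^2$, and
\[
(x_i-x_j)\times(y_i-y_j)=x_i\times y_i+x_j\times y_j-c_{ij},\qquad
c_{ij}=x_i\times y_j+x_j\times y_i .
\]
Since $\sum_ic_{ij}=\sum_jc_{ij}=0$, the array $(c_{ij})$ is orthogonal to the
other two terms. Therefore
\[
8\sum_{i<j}K_{\{i,j\}}\ge\sum_{i,j}|c_{ij}|^2
=2\Theta_2+2\Big|\sum_ix_i\otimes y_i\Big|^2-2(x\cdot y)^2,
\]
which gives \eqref{algebra}.

For $k=3$, consider the bilinear form
$\Xi(u,u')=(x\cdot u)(y\cdot u')-(y\cdot u)(x\cdot u')$ on $\RR^{3N}$. Let
$e_i^\ell$, with $i\le N$ and $\ell\le3$, be the standard basis. Since $x$ and
$y$ are orthogonal to $\sum_ie_i^\ell$, we have
\[
\Xi(e_i^\ell,e_j^{\ell'})=\frac1{N^2}\sum_{i',j'}\Big\{
\Xi(e_i^\ell-e_{i'}^\ell,e_j^{\ell'}-e_{i'}^{\ell'})
-\Xi(e_i^\ell-e_{i'}^\ell,e_{j'}^{\ell'}-e_{i'}^{\ell'})\Big\}.
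\]
If $u,u'\in\cV_J$, then $\Xi(u,u')^2\le K_J|u|^2|u'|^2$. Each ordered triple
$(i,j,i')$ is contained in some $J$ with $|J|=3$, and each such $J$ contains
$27$ ordered triples. By the Cauchy--Schwarz inequality,
\begin{align*}
2\big(\Theta_3-(x\cdot y)^2\big)
&=\sum_{i,j,\ell,\ell'}\Xi(e_i^\ell,e_j^{\ell'})^2\\
&\lesssim\frac1N\sum_{i,j,i',\ell,\ell'}
\Xi(e_i^\ell-e_{i'}^\ell,e_j^{\ell'}-e_{i'}^{\ell'})^2
\lesssim\frac1N\sum_{|J|=3}K_J .
\end{align*}
This completes the proof of \eqref{algebra}.

By Lagrange's identity in an orthonormal basis of $\cV_J$, the quantity
$K_J(x,y)$ is a sum of at most $15$ terms $(\Omega x\cdot y)^2$, with fixed
$\Omega\in\so(\cV_J)$ of norm one. Write $\Theta_k=\Theta_k(X,q)$. Since
$\beta^2\lesssim(\tau^{s_k}\Lambda)^{2\kappa}$, it follows from \eqref{radial},
\eqref{L2} and \eqref{algebra} that
\[
\EE\,\Theta_k\lesssim N^2\beta^{-2}(\tau^{s_k}\Lambda)^{2\kappa}.
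\]
We also have $\Theta_k\le|X|^2|q|^2$ and $\EE|q|^4\le\beta^{-4}\EE|Y|^4$. By
H\"older's inequality and \eqref{chi},
\begin{equation}\label{theta}
\EE\frac{\Theta_k}{|X|^2}\le
(\EE\,\Theta_k)^{1/2}\big(\EE|q|^4\,\EE|X|^{-4}\big)^{1/4}
\lesssim\frac N\tau(\tau^{s_k}\Lambda)^\kappa .
\end{equation}
For $k=3$, this reads
\begin{equation}\label{I3}
I(\tau)\lesssim\frac N\tau(\tau^{s/2}\Lambda)^\kappa .
\end{equation}

For $k=2$, one direction per particle is not controlled, and we estimate it
directly. The matrix $A(x)=|x|^{-2}\sum_ix_i\otimes x_i$ is non-negative and has
trace one. For a random vector $U$ in $\cV$, define the seminorm
$[U]^2=\EE\sum_jU_j\cdot A(X)U_j$. Then
\[
I(\tau)=[q]^2+\EE\frac{\Theta_2}{|X|^2},
\]
and \eqref{score} with Jensen's inequality gives
$[q]\le\sqrt n+\beta^{-1}[Z]$. Since $Z$ is independent of $X_0$, we have
$\EE\sum_jZ_j\cdot A(X_0)Z_j=N-1$. Moreover,
\[
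\|A(X)-A(X_0)\|\le2\Big|\frac X{|X|}-\frac{X_0}{|X_0|}\Big|
\le\frac{4\beta|Z|}{\alpha|X_0|}.
\]
Hence $[Z]^2\le N+C\beta\,\EE|Z|^3\,\EE|X_0|^{-1}\le N(1+C\beta)$, and so
$[q]^2\le N\beta^{-2}(1+C\beta)$. As $\beta^{-2}\le1+1/(2\tau)$ and
$\beta\lesssim(\tau^s\Lambda)^\kappa$, we deduce from \eqref{theta} that
\begin{equation}\label{I2}
I(\tau)\le\frac N{2\tau}\big\{1+C(\tau^s\Lambda)^\kappa\big\}.
\end{equation}

\subsection{The conclusion}

Put $\tau_1=\Lambda^{-2/s}$ and $\tau_2=\Lambda^{-1/s}$, so that
$\tau_1\le\tau_2\le1$. We bound $I$ by \eqref{I3} on $(0,\tau_1)$, by
\eqref{I2} on $(\tau_1,\tau_2)$, and by \eqref{bruijn} on $(\tau_2,\infty)$.
This gives
\[
\frac1N\cH(F)\le\frac12\log\frac{\tau_2}{\tau_1}+\frac32\log\frac1{\tau_2}+C
=\frac2s\log\Lambda+C,
\]
which is \eqref{key1}.

Next, let $\bar F$ be the law on $\RR^{3N}$ of the sum of $X_0$ and an
independent standard Gaussian vector in $\cV^\perp$. By \eqref{bruijn} and
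\eqref{I3},
\[
0\le\cH(F)-H_\delta(\bar F)=\int_0^\delta I(\tau)\,d\tau
\lesssim N(\delta^{s/2}\Lambda)^\kappa .
\]
Since $W_2(\bar F,F)^2\le\EE(|X_0|-\sqrt{3N})^2+3\lesssim1$, the estimate
\eqref{lip} gives $|H_\delta(\bar F)-H_\delta(F)|\lesssim(N/\delta)^{1/2}$. We
obtain \eqref{key2}, and Lemma \ref{key} is proved.

\section{Appendix}\label{ap}

We begin with the construction of the process. It uses Tanaka's coupling
\cite{Tan}, with the parametrization of the angles used in \cite{FG}. For
$\gamma\ge0$ and $s<1/2$, see also \cite{CF,Hey}. Put
\[
\Gamma(\theta)=2\pi\int_\theta^{\pi/2}b(\cos\vartheta)\sin\vartheta\,d\vartheta,
\qquad B_\ell=B\,{\bf1}_{\{\Phi(|z|)\Gamma(\theta)\le\ell\}} .
\]
Let $L_\ell$ be the bounded generator with the cross section $B_\ell$.

\begin{prop}\label{process}
As $\ell\to\infty$, the semigroups $e^{tL_\ell}$ converge strongly on
$C(\cS_N)$ to a Markov semigroup which is symmetric in $L^2(\mu_N)$. The
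corresponding laws $F_t$ satisfy \eqref{master} and depend weakly
continuously on $F_0$. If $\cH(F_{t_1})<\infty$ and $t_1\le t_2$, then
\begin{equation}\label{H-thm}
\cH(F_{t_2})+4\int_{t_1}^{t_2}D(F_t)\,dt\le\cH(F_{t_1}).
\end{equation}
\end{prop}

\begin{proof}
The Dirichlet forms of $L_\ell$ increase with $\ell$, and their limit is
finite on Lipschitz functions. By the monotone convergence theorem for closed
forms \cite{Sim}, the semigroups converge strongly in $L^2(\mu_N)$. To obtain
uniform convergence, it suffices to bound the Lipschitz constant of
$e^{tL_\ell}\varphi$ independently of $\ell$, for Lipschitz $\varphi$.

Let $G=\Gamma^{-1}$. In the cutoff process, a pair with relative velocity $z$
collides at rate $\ell/N$, with a uniform azimuth and with
$\theta=G(y/\Phi(|z|))$, where $y$ is uniform in $(0,\ell)$. By \eqref{ang}, we
have $G\in L^2(0,\infty)$ and $y|G'(y)|\lesssim G(y)$. Hence
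$\|\partial_uG(\cdot/u)\|_{L^2}\lesssim u^{-1/2}$, which gives
\[
\|G(\cdot/u)-G(\cdot/\tilde u)\|_{L^2}\lesssim|\sqrt u-\sqrt{\tilde u}| .
\]
We couple two processes $V_t,\tilde V_t$ by using the same collision times,
pairs and variables $y$. If $z=|z|\omega$ and $\tilde z=|\tilde z|\tilde\omega$,
we match the azimuths by a rotation which takes $\omega$ to $\tilde\omega$ and
whose axis is orthogonal to both. The azimuthal mean of
$\sigma\cdot\tilde\sigma$ is then
\[
(\omega\cdot\tilde\omega)\cos\theta\cos\tilde\theta
+\frac{1+\omega\cdot\tilde\omega}2\sin\theta\sin\tilde\theta
\ge(\omega\cdot\tilde\omega)\cos(\theta-\tilde\theta).
\]
A collision changes $|V-\tilde V|^2$ by
$|z||\tilde z|(\omega\cdot\tilde\omega-\sigma\cdot\tilde\sigma)$, whose mean is
at most $|z||\tilde z|(\theta-\tilde\theta)^2/2$. Its integral in $y$ is bounded by
\[
C|z||\tilde z|\Big(\sqrt{\Phi(|z|)}-\sqrt{\Phi(|\tilde z|)}\Big)^2
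\le C_{N,\varepsilon}|z-\tilde z|^2 .
\]
Thus $\EE|V_t-\tilde V_t|^2\le e^{C_{N,\varepsilon}t}|V_0-\tilde V_0|^2$, which is
the required bound. Since $L_\ell\varphi\to L\varphi$ uniformly for
$\varphi\in C^2$, we also get \eqref{master}.

Suppose that $F_{t_1}$ is continuous and positive. For the cutoff process,
\eqref{H-thm} follows from $(u-u')(\log u-\log u')\ge4(\sqrt u-\sqrt{u'})^2$.
We replace $B_\ell$ by $B_{\ell'}\le B_\ell$ in the dissipation, let
$\ell\to\infty$, and then let $\ell'\to\infty$. In general, we approximate
$F_{t_1}$ in $L^1$ by the heat flow on $\cS_N$, which does not increase $\cH$.
The inequality passes to the limit, because the semigroup contracts $L^1$,
and $\cH$ and $D$ are lower semicontinuous on $L^1$.
\end{proof}

The first part of the next proposition is the usual Povzner argument, cf.\
\cite{MM,Hey}.

\begin{prop}\label{moments}
Let $p>2$. The following estimates hold with $C=C(b,\gamma,p)$.

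\noindent{\rm(1)} If $\gamma\ge0$, then $m_p(F_t)\le\max\{m_p(F_0),C\}$. If
$\gamma>0$, then also $m_p(F_t)\le C(1+t^{-p/\gamma})$.

\noindent{\rm(2)} If $\gamma<0$, $p\le3$ and $\cH(F_0)<\infty$, then
\[
\frac d{dt}m_p(F_t)\le Cm_p(F_t)+C(D(F_t)/N)^{1/2}.
\]
\end{prop}

\begin{proof}
Put $\chi=|v'|^p+|v_*'|^p-|v|^p-|v_*|^p$ and
$\Psi(v,v_*)=\int b\,\chi\,d\sigma$. The azimuthal mean of $\chi$ is
$O(\theta^2)$, locally uniformly. Hence $\Psi$ is continuous, and it is symmetric
and homogeneous of degree $p$. For $|v|=1$,
\[
\Psi(v,0)=\int b\,\Big(\cos^p\frac\theta2+\sin^p\frac\theta2-1\Big)d\sigma<0 .
\]
By compactness, there are $c,C>0$ such that
\[
\Psi(v,v_*)\le-c(|v|^p+|v_*|^p)+C(|v|^{p-1}|v_*|+|v||v_*|^{p-1}).
\]
By \eqref{master},
\[
\frac d{dt}m_p(F_t)=\frac1{N^2}\sum_{i<j}\int\Phi(|v_i-v_j|)\Psi(v_i,v_j)\,dF_t .
\]

Let $0\le\gamma\le1$. On $\cS_N$ we have
$N^{-1}\sum_j|v_i-v_j|^\gamma|v_j|\lesssim1+|v_i|^\gamma$. We also have
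$N^{-1}\sum_{j\ne i}|v_i-v_j|^\gamma\ge\frac23|v_i|^\gamma-C$, with $C=0$ if
$\gamma=0$. Young's and Jensen's inequalities give
\[
\frac d{dt}m_p\le C-c\,m_{p+\gamma}\le C-c\,m_p^{1+\gamma/p},
\]
and (1) follows.

Let $\gamma<0$. The pairs with $|v_i-v_j|>1$ contribute $O(m_p)$, since
$\Phi\le1$ there. For the other pairs, we symmetrize with respect to the
collision, first with $B_\ell$ in place of $B$. By the Cauchy--Schwarz
inequality, their contribution is at most
\[
C\Big(\frac{D(F_t)}N\Big)^{1/2}\Big(\frac1{N^2}\sum_{i<j}
\iint B\,{\bf1}_{\{|v_i-v_j|\le1\}}\,\chi^2\,d\sigma dF_t\Big)^{1/2}.
\]
The gradient of $y\mapsto|u+y|^p+|u-y|^p$ is $O(|y|(|u|+|y|)^{p-2})$. Hence
$|\chi|\lesssim\theta|v-v_*|^2(|v|+|v_*|)^{p-2}$. Since $r^4\Phi(r)\le1$ for
$r\le1$, and $2p-4\le2$, the last factor is bounded by a constant.
\end{proof}

We next compare $\cH$ with Gaussian relative entropies.

\begin{prop}\label{marginal}
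For every probability measure $F$ on $\cS_N$, we have
$H(F^{(N-2)})\le\cH(F)+C\log N$.
\end{prop}

\begin{proof}
For independent standard Gaussian vectors $Z_1,\dots,Z_k$ in $\RR^3$, the pair
$(\sum Z_i,\sum|Z_i|^2)$ has the density
\[
g_k(u,E)=(2\pi k)^{-3/2}e^{-|u|^2/2k}\,\phi_{3k-3}(E-|u|^2/k),
\]
where $\phi_d$ is the density of $\chi_d^2$. The measure $\mu_N$ is the Gaussian
measure conditioned on the value $(0,3N)$ of this pair. Therefore the density
of $\mu_N^{(N-2)}$ with respect to the Gaussian measure is
\[
g_2\Big(-\sum_{i\le N-2}v_i,\ 3N-\sum_{i\le N-2}|v_i|^2\Big)\Big/g_N(0,3N)
\lesssim N^2 .
\]
Indeed, $\phi_3$ is bounded, and $\phi_{3N-3}(3N)\gtrsim N^{-1/2}$ by Stirling's
formula. The entropy of $F^{(N-2)}$ relative to $\mu_N^{(N-2)}$ is at most
$\cH(F)$, and the claim follows.
\end{proof}

The use of the HWI inequality to compare entropies of many particles is taken
from Hauray and Mischler \cite{HM}.

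\begin{prop}\label{coarse}
Let $0<\delta\le1$. If $\lambda,\lambda'$ are probability measures on $\RR^d$
with second moments at most $d$, then
\begin{equation}\label{lip}
|H_\delta(\lambda)-H_\delta(\lambda')|\le(2d/\delta)^{1/2}W_2(\lambda,\lambda').
\end{equation}
If $F$ is a symmetric probability measure on $\cS_N$ with $m_p(F)\le m$, where
$p>2$, and if $a=\min\{2,p-2\}/40$, then
\begin{equation}\label{emp}
\Big|\frac1NH_\delta(F)-\int H_\delta(\pi_V)\,dF(V)\Big|
\le C_{p,m}\,\delta^{-1/2}N^{-a}.
\end{equation}
\end{prop}

\begin{proof}
The HWI inequality of Otto and Villani \cite{OV} implies
\[
H(\lambda)-H(\lambda')\le W_2(\lambda,\lambda')\,\mathcal I(\lambda)^{1/2},
\]
where $\mathcal I$ is the Fisher information relative to the Gaussian measure.
The formula \eqref{score} holds in $\RR^d$ for any law of $X_0$, and it gives
$\mathcal I(P_\delta\lambda)\le d+d/(2\delta)$. Since $P_\delta$ contracts
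$W_2$, we obtain \eqref{lip}.

Let $R=N^{1/20}$. If $|v|>R$, put $v^\flat=0$. Otherwise, define $v^\flat$ by
rounding the coordinates of $v$ towards zero to multiples of $1/R$. Then
$|v^\flat|\le\min\{|v|,R\}$, and $v^\flat$ takes $K\lesssim R^6$ values. If $V$
has the law $F$, then $\EE|V-V^\flat|^2\le N(3R^{-2}+mR^{2-p})$. By
\eqref{lip}, replacing $V$ by $V^\flat$ changes both terms in \eqref{emp} by
$O(\delta^{-1/2}N^{-a})$.

The empirical measure $\pi$ of $V^\flat$ takes at most $(N+1)^K$ values. By
symmetry, the law of $V^\flat$ given $\pi$ is the uniform measure $U_\pi$ on
the configurations with empirical measure $\pi$. The entropy of a mixture of
$M$ measures differs from the mean of their entropies by at most $\log M$.
Hence the law $F^\flat$ of $V^\flat$ satisfies
\[
|H_\delta(F^\flat)-\EE H_\delta(U_\pi)|\le K\log(N+1)\lesssim N^{3/10}\log N .
\]
A sample from $\pi^{\otimes N}$ can be given the empirical measure $\pi$ by
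changing, on average, at most $\sum_v(N\pi(\{v\}))^{1/2}\le(NK)^{1/2}$ of its
entries. Applying a common random permutation to the two vectors, we get
$W_2(U_\pi,\pi^{\otimes N})^2\le4R^2(NK)^{1/2}$. Since
$H_\delta(\pi^{\otimes N})=NH_\delta(\pi)$, the estimate \eqref{lip} gives
\[
\Big|\frac1NH_\delta(U_\pi)-H_\delta(\pi)\Big|
\lesssim\delta^{-1/2}R\,(K/N)^{1/4}\lesssim\delta^{-1/2}N^{-1/8}.
\]
Adding the three errors, we obtain \eqref{emp}.
\end{proof}

Finally, we show that two opposite beams attain the rate in \eqref{main}. They
spread by about $t^{1/2s}$ across their common line, but only by about
$t^{1/s}$ along it.

\begin{prop}\label{sharp}
Let $0\le\gamma\le1$, and let $N$ be even. Let $F_0=\delta_{V^0}$, where half of
the velocities $v_i^0$ are equal to $(0,0,\sqrt3)$ and the others to
$(0,0,-\sqrt3)$. For $0<\eta<1$ and $0<t\le1$,
\[
\cH(F_t)\ge(N-2)\Big\{\frac{2(1-\eta)}s\log\frac1t-C_\eta\Big\}-C\log N .
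\]
\end{prop}

\begin{proof}
All the velocities $v_i(t)$ have the same law up to sign. By Proposition
\ref{moments}, their moments of every order are bounded uniformly in $N$ and
$t$. Put $y=v_i(t)-v_i^0$. For a collision with $z=v_i-v_j$ and azimuth $\phi$,
\[
2\xi\cdot(v_i'-v_i)=(\cos\theta-1)\,\xi\cdot z+|\xi\times z|\sin\theta\cos\phi .
\]
The azimuthal mean of $e^{\sqrt{-1}\,\xi\cdot(v_i'-v_i)}-1$ is thus bounded by
a constant times
$\min\{1,\theta^2|\xi||z|\}+\min\{1,\theta^2|\xi\times z|^2\}$. By \eqref{master}
and \eqref{ang},
\begin{equation}\label{char}
\frac d{dt}\EE(1-\cos\xi\cdot y)\lesssim\frac1N\sum_j
\EE\,|z|^\gamma\big\{(|\xi||z|)^s+|\xi\times z|^{2s}\big\}.
\end{equation}
Recall that $\PP(|u|>r)\lesssim\sup_{|\lambda|\le1/r}\EE(1-\cos\lambda u)$ for a
real random variable $u$. Hence
\begin{equation}\label{spread}
\PP(|y|>r)\lesssim t\,r^{-2s},\qquad0<r\le1 .
\end{equation}
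Let $z_\perp$ be the component of $z$ orthogonal to the third axis. It vanishes
at $t=0$, so \eqref{spread} gives
$\EE\min\{1,|z_\perp|\}^{2s/(1-\eta)}\le C_\eta t$. By H\"older's inequality and
the moment bounds, $\EE|z|^\gamma|z_\perp|^{2s}\le C_\eta t^{1-\eta}$. Inserting
this into \eqref{char} with $\xi=(0,0,\lambda)$, we get
\[
\EE(1-\cos\lambda y_3)\le C_\eta\big(t|\lambda|^s+t^{2-\eta}|\lambda|^{2s}\big).
\]
It follows that, with probability at least $1-C_\eta t^\eta$,
\[
|y_1|,\,|y_2|\le t^{(1-\eta)/2s},\qquad|y_3|\le t^{(1-\eta)/s}.
\]
These inequalities confine $v_i(t)$ to a box of Gaussian measure at most
$t^{2(1-\eta)/s}$. A probability measure which gives mass $u$ to a set of
Gaussian measure $u'$ has entropy at least $u\log(1/u')-\log2$. Hence the law of
each $v_i(t)$ has entropy at least $\frac{2(1-\eta)}s\log\frac1t-C_\eta$.
Superadditivity and Proposition \ref{marginal} finish the proof.
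\end{proof}

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg,
Entropy dissipation and long-range interactions,
Arch. Ration. Mech. Anal. {\bf 152} (2000), 327--355.

\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu and T. Yang,
Smoothing effect of weak solutions for the spatially homogeneous Boltzmann
equation without angular cutoff, Kyoto J. Math. {\bf 52} (2012), 433--463.

\bibitem{CCLLV} E. A. Carlen, M. C. Carvalho, J. Le Roux, M. Loss and C. Villani,
Entropy and chaos in the Kac model, Kinet. Relat. Models {\bf 3} (2010), 85--122.

\bibitem{Car} K. Carrapatoso, Quantitative and qualitative Kac's chaos on the
Boltzmann's sphere, Ann. Inst. Henri Poincar\'e Probab. Stat. {\bf 51} (2015),
993--1039.

\bibitem{CF} R. Cortez and J. Fontbona, Quantitative uniform propagation of
chaos for Maxwell molecules, Comm. Math. Phys. {\bf 357} (2018), 913--941.

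\bibitem{Ein} A. Einav, A few ways to destroy entropic chaoticity on Kac's
sphere, arXiv:1208.6575.

\bibitem{FW} X. Feng and Z. Wang, Kac's program for the Landau equation,
arXiv:2506.14309.

\bibitem{Fou} N. Fournier, Finiteness of entropy for the homogeneous Boltzmann
equation with measure initial condition, Ann. Appl. Probab. {\bf 25} (2015),
860--897.

\bibitem{FG} N. Fournier and H. Gu\'erin, On the uniqueness for the spatially
homogeneous Boltzmann equation with a strong angular singularity,
J. Stat. Phys. {\bf 131} (2008), 749--781.

\bibitem{FM} N. Fournier and S. Mischler, Propagation of chaos for the
homogeneous Boltzmann equation with moderately soft potentials,
arXiv:2512.24065.

\bibitem{HM} M. Hauray and S. Mischler, On Kac's chaos and related problems,
J. Funct. Anal. {\bf 266} (2014), 6055--6157.

\bibitem{Hey} D. Heydecker, Kac's process with hard potentials and a moderate
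angular singularity, arXiv:2008.12943.

\bibitem{Hor} L. H\"ormander, Hypoelliptic second order differential equations,
Acta Math. {\bf 119} (1967), 147--171.

\bibitem{Kac} M. Kac, Foundations of kinetic theory, Proc. Third Berkeley Symp.
Math. Statist. Probab., vol. III, Univ. California Press, 1956, 171--197.

\bibitem{Liu} C. Liu, Quantitative propagation of chaos for Kac's approximation
of the Boltzmann equation with soft potentials, arXiv:2612.39622.

\bibitem{LV} J. Lukkarinen and A. Vuoksenmaa, Generation of chaos in the
cumulant hierarchy of the stochastic Kac model, arXiv:2407.17068.

\bibitem{MM} S. Mischler and C. Mouhot, Kac's program in kinetic theory,
Invent. Math. {\bf 193} (2013), 1--147.

\bibitem{MWY} Y. Morimoto, S. Wang and T. Yang, Measure valued solutions to the
spatially homogeneous Boltzmann equation without angular cutoff,
J. Stat. Phys. {\bf 165} (2016), 866--906.

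\bibitem{MY} Y. Morimoto and T. Yang, Villani conjecture on smoothing effect of
the homogeneous Boltzmann equation with measure initial datum, arXiv:1210.0296.

\bibitem{OV} F. Otto and C. Villani, Generalization of an inequality by
Talagrand and links with the logarithmic Sobolev inequality,
J. Funct. Anal. {\bf 173} (2000), 361--400.

\bibitem{Sim} B. Simon, A canonical decomposition for quadratic forms with
applications to monotone convergence theorems, J. Funct. Anal. {\bf 28} (1978),
377--385.

\bibitem{Szn} A.-S. Sznitman, Topics in propagation of chaos, Lecture Notes in
Math. {\bf 1464}, Springer, 1991, 165--251.

\bibitem{Tan} H. Tanaka, Probabilistic treatment of the Boltzmann equation of
Maxwellian molecules, Z. Wahrsch. Verw. Gebiete {\bf 46} (1978), 67--105.

\bibitem{TV} G. Toscani and C. Villani, Probability metrics and uniqueness of
the solution to the Boltzmann equation for a Maxwell gas,
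J. Stat. Phys. {\bf 94} (1999), 619--637.

\bibitem{Vil} C. Villani, Cercignani's conjecture is sometimes true and always
almost true, Comm. Math. Phys. {\bf 234} (2003), 455--490.

\end{thebibliography}
\end{document}
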